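\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=27mm]{geometry}
\newcommand{\Z}{\mathbb Z}\newcommand{\R}{\mathbb R}\newcommand{\D}{\mathbb D}
\newcommand{\G}{\mathbb G}\newcommand{\Pm}{\mathbb P}\newcommand{\E}{\mathbb E}
\newcommand{\Q}{\mathbb Q}\newcommand{\M}{\mathbf M}\newcommand{\eps}{\varepsilon}
\newcommand{\cE}{\mathcal E}\newcommand{\cD}{\mathcal D}\newcommand{\cS}{\mathcal S}
\newcommand{\cX}{\mathcal X}\newcommand{\cO}{\mathcal O}\newcommand{\cA}{\mathcal A}
\newcommand{\cR}{\mathcal R}\newcommand{\cK}{\mathcal K}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\begin{document}
\title{Duality of critical levels for the two-dimensional\\ discrete Gaussian free field}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Drewitz, Elias, Pr\'evost, Tykesson and Viklund showed that the critical level for percolation of the discrete Gaussian free field in the disk lies in $(0,\sqrt{\pi/2}]$. We prove that the critical levels for nearest-neighbor and for $*$-connections add up to exactly $\sqrt{\pi/2}$, and that the first is strictly smaller than $\sqrt{\pi/8}$. Neither depends on the ball from which connections start, there is no percolation at criticality, and below the critical level clusters reach the boundary of the lattice disk. The main step is a height gap lemma which needs no symmetry between the two sides of an interface. We also prove the conjecture of the same authors that the vacant set of the random walk excursion cloud reaches the lattice boundary at every intensity below $\pi/3$.
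\end{abstract}
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Background and main result}

Let $\D$ be the open unit disk and $\D_n=n^{-1}\Z^2\cap\D$. The discrete Gaussian free field (dGFF) $\varphi$ on $\D_n$ is the centered Gaussian field whose covariance is one quarter of the expected number of visits of simple random walk killed outside $\D_n$. We ask for which $h$ the set $\{\varphi\ge h\}$ joins the bulk of the disk to its boundary.

We consider three notions of connection. Let $\G_0$ be the square lattice. Let $\G_1$ be obtained by adding the south-west to north-east diagonal of every face, and $\G_2$ by adding both diagonals, so that $\G_2$-paths are $*$-paths. The field is the same in all three cases. Write $p_i(n,r,\eps,h)$ for the probability that a $\G_i$-path in $\{x\in\D_n:\varphi_x\ge h\}$ joins $\{|x|<r\}$ to $\{|x|\ge1-\eps\}$. When $\eps=0$ we require instead that the path ends at a $\G_i$-neighbor of the complement of $\D_n$. The critical level introduced in \cite{DEPTV} is
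\[
h_*^d(r)=\inf\Big\{h:\ \lim_{\eps\to0}\liminf_{n\to\infty}p_0(n,r,\eps,h)=0\Big\}.
\]
The main theorem of \cite{DEPTV} states that for $r\in(0,1)$,
\begin{equation}\label{old}
0<h_*^d(r)\le\sqrt{\pi/2}<\sqrt{2u_*^d(r)},
\end{equation}
where $u_*^d(r)=\pi/3$ is the critical intensity for the vacant set of the random walk excursion cloud, and also for its Brownian limit. Whether $h_*^d(r)$ depends on $r$, or on how close to the boundary the path must come, is left open in \cite[Remarks 2.11 and 6.6]{DEPTV}. We answer both questions and replace the upper bound on $h_*^d(r)$ by an identity.

\begin{theorem}\label{main}
There are constants $\lambda_0,\lambda_1,\lambda_2>0$ such that for $i\in\{0,1,2\}$ and all $r\in(0,1)$,
\begin{align}
\liminf_{n\to\infty}p_i(n,r,0,h)&>0\quad\text{if }h<\lambda_i,\label{super}\\
\lim_{\eps\to0}\limsup_{n\to\infty}p_i(n,r,\eps,h)&=0\quad\text{if }h\ge\lambda_i.\label{sub}
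\end{align}
They satisfy $\lambda_0+\lambda_2=2\lambda_1=\sqrt{\pi/2}$ and $\lambda_0<\lambda_2$. In particular,
\[
0<h_*^d(r)=\lambda_0=\sqrt{\frac\pi2}-\lambda_2<\sqrt{\frac\pi8}.
\]
\end{theorem}

The constant $\lambda_0$ is the mean depth of the field below level $h$ along the boundary of a large cluster, see Theorem~\ref{gap}. We do not obtain a closed formula for it.

Our second result concerns the other parameter in \eqref{old}. Let $\mathcal V_n^u$ be the set of vertices of $\D_n$ not visited by the excursion cloud of intensity $u$, see Section~\ref{s.iso}. For $u<\pi/3$, it is shown in \cite{DEPTV} that $\mathcal V_n^u$ joins the origin to distance $n^{-1/7}$ from the boundary with probability bounded below. The following settles the conjecture in \cite[Remark 2.11]{DEPTV}.

\begin{theorem}\label{vacant}
If $u<\pi/3$, the probability that a nearest-neighbor path in $\mathcal V_n^u$ joins $0$ to a neighbor of the complement of $\D_n$ is bounded away from zero as $n\to\infty$.
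\end{theorem}

\subsection{Relation to other models and earlier work}

For Bernoulli site percolation on $\Z^2$, the nearest-neighbor and $*$-thresholds add up to one \cite{Russo}, and the former exceeds $1/2$ \cite{Higuchi}. Theorem~\ref{main} is the counterpart of these two facts, with the height gap $\sqrt{\pi/2}$ of the continuum field in the role of the constant one.

The closest earlier result is the height gap lemma of Schramm and Sheffield \cite{SS1}. On a triangulation, they show that the field averages to $\pm\lambda$ on the two sides of a zero level line, and $\lambda$ is identified in \cite{SS2}. This is the self-dual situation of $\G_1$. The value $\lambda_1=\sqrt{\pi/8}$, and with it the weak inequality $\lambda_0\le\sqrt{\pi/8}$, is what their work leads one to expect. For $\G_0$ the two sides of an interface obey different rules, and it turns out that they have different heights. From \cite{SS1} we take the idea of viewing the field from the point where a random walk hits the interface, and the moment bound of their Lemma~3.1. We do not use their theorem, and SLE plays no role in the proof of Theorem~\ref{main}.

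For $\G_0$, Ding, Wirth and Wu \cite{DWW} proved that the average of the field on the boundary of a cluster is below the level by at least a constant. This is the source of the lower bound in \eqref{old}. More recent work treats one-arm and circuit probabilities \cite{BGL} and two-sided level sets \cite{FX}. We know of no improvement of \eqref{old} in the literature.

On the cable system \cite{Lupu} the field equals the level on cluster boundaries, which leads to exact formulas. Theorem~\ref{formula} below is the connection formula of Lupu and Werner \cite{LW} with the level moved by $\lambda_i$. The change of measure and the differential formula in its proof are analogues of those used on cable systems in \cite{DPR}.

\subsection{Comments on the proofs and outline of the paper}

Let $a^+$ and $a^-$ be the largest and smallest possible limits of the mean of the field at the point where a random walk hits a large cluster. We show that with positive probability the surroundings of this point contain a standard pattern, inside which the rest of the configuration is forgotten. If $a^-<a^+$, this lets us improve one of the two constants, which is absurd. Showing in this way that two extremal constants coincide is in the spirit of \cite{GM}.

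Once the boundary height is known, the law of a cluster depends explicitly on the boundary condition, and analytic continuation gives exact crossing probabilities. In an annulus they locate the threshold. In a square, planar duality turns them into the equation $2^{-2(\lambda_0+\lambda_2)^2/\pi}=1/2$. The strict inequality comes from the enhancement method of Aizenman and Grimmett \cite{AG}.

Section~\ref{s.def} contains the definitions and the two intermediate theorems, and Section~\ref{s.apriori} the moment bounds. The intermediate theorems are proved in Sections~\ref{s.gap} and~\ref{s.formula}, Theorem~\ref{main} in Section~\ref{s.crit}, and Theorem~\ref{vacant} in Section~\ref{s.vacant}. Appendix~\ref{s.pattern} constructs the pattern.

Constants $c,C\in(0,\infty)$ may change from line to line. They may depend on fixed ratios of scales, but never on the scales themselves, which are assumed large. We write $o_L(1)$ for a quantity tending to $0$ as $L\to\infty$.

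\section{Definitions and results}\label{s.def}

\subsection{Notation}

We work on $\Z^2$, so $\D_n$ is scaled up by $n$. Let $B(x,R)$ be the set of vertices within Euclidean distance $R$ of $x$, let $B(R)=B(0,R)$, and let $\partial D$ be the outer vertex boundary of a set $D$. Simple random walk is denoted by $S$ and is independent of the field.

Fix $\G=\G_i$. A vertex is \emph{open} if $\varphi_x\ge0$ and \emph{closed} otherwise; we call this its color. Open paths and clusters refer to $\G$. Circuits, neighbors and connectedness otherwise refer to $\G_0$. Thus no $\G$-path crosses a circuit without visiting it. Given a nonempty set $A$ of open vertices, let
\[
\cO=\text{the union of the open clusters meeting }A,\qquad K=\cO\cup\{\G\text{-neighbors of }\cO\}.
\]

We use standard random walk estimates from \cite{LL}. In particular, by Beurling's estimate there is $\alpha\in(0,1)$ such that the walk crosses an annulus of radii $\ell<R$, while avoiding a given $\G_2$-path across that annulus, with probability at most $C(\ell/R)^\alpha$.

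\subsection{Discrete Gaussian free field}

For finite $D$, let $\cE(f,f')=\sum(f_x-f_y)(f'_x-f'_y)$, the sum being over edges with an endpoint in $D$. The dGFF in $D$ with exterior values $g:D^c\to\R$ equals $g$ off $D$ and has density proportional to $e^{-\cE(\varphi,\varphi)/2}$. Its covariance is denoted by $G_D$. It satisfies the Markov property and the FKG inequality. If $f$ vanishes off $D$, then $\cE(\varphi,f)$ is centered Gaussian with variance $\cE(f,f)$, and for any event $F$,
\begin{equation}\label{CM}
\Pm(\varphi\in F)=\E\big[e^{-\cE(\varphi,f)-\cE(f,f)/2};\,\varphi+f\in F\big]\ge e^{-\cE(f,f)}\,\Pm(\varphi+f\in F)^2.
\end{equation}
If $\chi U$ vanishes off $D$ and $U$ is harmonic wherever $\chi U\ne0$, summation by parts gives
\begin{equation}\label{cacc}
\cE(\chi U,\chi U)=\sum U_xU_y(\chi_x-\chi_y)^2 .
\end{equation}
Suppose that $\cE(\chi,\chi)\le C$ and that $|U|\le M$ near the support of $\chi$. By \eqref{CM} and \eqref{cacc}, the probabilities $P,P'$ under $\varphi$ and $\varphi+U$ of an event determined on $\{\chi=1\}$ then satisfy
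\begin{equation}\label{comp}
c(M)P^2\le P'\le C(M)P^{1/2}.
\end{equation}
This allows us to change boundary values away from the region of interest. Let $\eta(w,R)$ be the maximum over $B(w,0.9R)$ of the modulus of the harmonic extension of $\varphi|_{\partial B(w,R)}$. On $\{\eta(w,R)\le M\}$, \eqref{comp} compares the law of $\varphi$ on $B(w,0.8R)$, given $\varphi$ off $B(w,R)$, with that of the zero boundary field.

For $f$ vanishing off $D$, put $\partial_fF=-\E[\cE(\varphi,f);F]=-\frac{d}{ds}\Pm(\varphi+sf\in F)|_{s=0}$. This is linear in $f$.

\begin{lemma}\label{piv}
Let $f\ge0$, and let $F$ be decreasing in the values of $\varphi$ on the support of $f$. Then $\partial_fF\ge0$. If $M^{-1}\le\cE(f,f)\le M$, then
\[
\Pm\big(\varphi\in F,\ \varphi+f\notin F,\ |\cE(\varphi,f)|\le M\big)\le C(M)\,\partial_fF .
\]
\end{lemma}

\begin{proof}
Let $b^2=\cE(f,f)$ and write $\varphi=\varphi'+\xi f/b$, where $\xi=\cE(\varphi,f)/b$ is standard normal and independent of $\varphi'$. Almost surely $F=\{\xi<\vartheta\}$ for some $\vartheta=\vartheta(\varphi')\in[-\infty,\infty]$, so $\partial_fF=b\,\E[e^{-\vartheta^2/2}]/\sqrt{2\pi}$. On the event in the statement $\xi<\vartheta\le\xi+b$, whence $|\vartheta|\le C(M)$.
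\end{proof}

\subsection{Excursions and the isomorphism theorem}\label{s.iso}

Give a nearest-neighbor path $e=(e_0,\dots,e_m)$ the mass $\mu(e)=4^{1-m}$. It is an \emph{excursion} in $D$ if its endpoints are outside $D$ and its other vertices are in $D$. The excursion cloud of intensity $u$ is the Poisson process of excursions with intensity measure $u\mu$.

We use the following part of \cite[Proposition 2.4]{ALS}. If $g\ge0$ on $\partial D$, the dGFF can be coupled with a Poisson process of excursions of intensity $\frac12g(e_0)g(e_m)\mu(e)$ so that $\varphi>0$ on all of them. We record two consequences.

First let $D$ be a disk, annulus or square of size $n$, let $x\in\partial D$ and $R\le cn$. At each dyadic scale, the excursions which go around $x$ at that scale have mass at least $c$. Hence if $g\ge0$, and $g\ge t$ on $\partial D\cap B(x,R)$, then
\begin{equation}\label{cut}
\Pm\big(\text{no open excursion in $B(x,R)$ separates $B(x,\ell)$ from $B(x,R)^c$ in }D\big)\le(C\ell/R)^{ct^2}.
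\end{equation}
The same holds with signs and colors reversed.

Next, a \emph{bump of scale} $\ell$ is a function $f$ with $0\le f\le1$ and $|\Delta f|\le C\ell^{-2}$ whose support has diameter at most $\ell$. For each $\ell$, fix a partition of unity $(\chi_j)$ into such bumps, indexed by a grid of mesh comparable to $\ell$. A set $X$ is \emph{$(M,\ell)$-tame} if
\begin{itemize}
\item[(i)] every point of $X$ is surrounded, at distance between $\ell$ and $2\ell$, by a circuit on which $\varphi>-M$ and by one on which $\varphi<M$;
\item[(ii)] $|\cE(\varphi,\chi_j)|\le M$ whenever the support of $\chi_j$ comes within $2\ell$ of $X$.
\end{itemize}
Apply the isomorphism to $M\pm\varphi$ and to finitely many annuli. For the zero boundary field in $B(R)$ and a fixed ratio $\ell/R\le1/50$, this gives
\begin{equation}\label{tame}
\Pm\big(B(0.8R)\text{ is not $(M,\ell)$-tame}\big)\le Ce^{-cM^2}.
\end{equation}
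To \emph{raise} (or \emph{lower}) the field along $X$ is to add (or subtract) $M\sum\chi_j$, summed over the $j$ in (ii). This changes the field only within distance $3\ell$ of $X$. If $X$ was tame, it becomes \emph{open-lined} (or \emph{closed-lined}): each of its points is surrounded by an open (or closed) circuit at distance between $\ell$ and $2\ell$. Two such circuits around points $3\ell/2$ apart must intersect. So the circuits lining a curve of diameter at least $10\ell$ form a connected set.

\subsection{Statements of the intermediate results}

An \emph{environment} of size $N$ consists of
\begin{itemize}
\item exterior values $g$ for $D=B(N)$, with $|g|\le N^{\alpha/2}$ on $\partial D$;
\item a nonempty set $A\subset D^c$ of open vertices, and a set $T\subset D^c$ such that $\cD=\{K\cap T=\varnothing\}$ has positive probability;
\item a starting point $S_0\in D^c$;
\item weights $\Psi_j=\Psi(S_0,\dots,S_j)\in[0,1]$ which vanish when $S_j\notin B(N/2)$ and satisfy $|\Psi_j-\Psi_{j'}|\le N^{-1}\operatorname{diam}S[j,j']$ for $j\le j'$.
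\end{itemize}
Open paths and the walk may use all of $\Z^2$. Let $\tau$ be the hitting time of $K$ by $S$. Put $\psi(x)=(1/2-|x|)^+$. Then $\psi(S_j/N)$ is a valid weight. It remains one when multiplied by the indicator that $S[0,j]$ has visited, or has not visited, a given subset of $D^c$.

\begin{theorem}\label{gap}
There is $\lambda=\lambda_i>0$ such that, uniformly over environments of size $N$,
\[
\E\big[(\varphi(S_\tau)+\lambda)\Psi_\tau\,\big|\,\cD\big]\longrightarrow0\qquad\text{as }N\to\infty.
\]
\end{theorem}

For the next result we consider two geometries. In the \emph{annulus}, $A=B(\rho n)$ with $\rho\in(0,1)$, $I=\{|x|\ge n\}$, and $D$ is the rest of $\Z^2$. In the \emph{square}, $D=\{1,\dots,n\}^2$, $A$ is one side or two opposite sides of $\partial D$, and $I$ is a fixed macroscopic segment of a side, with $d(A,I)\ge cn$. Let $J=D^c\setminus(A\cup I)$. Fix $a>0$, and let $\Pm_\theta$ be the law of the dGFF with values
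\[
a\text{ on }A,\qquad-\lambda+\theta\text{ on }I,\qquad-\lambda\text{ on }J.
\]
The mass $\mathfrak c_n$ of excursions from $I$ to $A$ is the flux through $I$ of the harmonic measure of $A$, and it converges to its continuum analogue $\mathfrak c$. In the annulus $\mathfrak c=2\pi/\log(1/\rho)$. For two opposite sides of the square, conformal invariance gives
\begin{equation}\label{log2}
\mathfrak c=\int_0^1\int_{-\infty}^{-1}\frac{dy\,dx}{\pi(x-y)^2}=\frac{\log2}\pi .
\end{equation}

\begin{theorem}\label{formula}
For every $\theta\in\R$,
\begin{equation}\label{eq.formula}
\lim_{\eps\to0}\liminf_{n\to\infty}\Pm_\theta\big(d(K,I)>\eps n\big)=\exp\big(-2\mathfrak c\,(a+\lambda)\,\theta^+\big),
\end{equation}
and the same holds with $\limsup$. In the annulus, $\Pm_\theta(K\cap I=\varnothing)$ converges to the same value.
\end{theorem}

\section{The field near an interface}\label{s.apriori}

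We begin with a version of \cite[Lemma 3.1]{SS1}.

\begin{lemma}\label{onesided}
Condition the dGFF in $D$ on $V_+\subset D$ being open and $V_-\subset D$ being closed, and let $H$ be the harmonic extension of its values on $V_+\cup V_-\cup D^c$. Suppose that each vertex of $V_+$ is within two steps of $V_-\cup D^c$. Then for $p\ge1$,
\[
\|H(x)^+\|_p\le C_p+E_x\big[g^+(S_\zeta);\ S[0,\zeta]\cap V_-=\varnothing\big],
\]
where $\zeta$ is the exit time from $D$. The same holds with the signs exchanged.
\end{lemma}

\begin{proof}
Put $m(v)=\|\varphi_v^+\|_p$, so that $m=0$ on $V_-$ and $m=g^+$ off $D$. Let $v\in V_+$, and let $\bar\varphi_v$ be the average of $\varphi$ over its neighbors. Given the other values, $\varphi_v$ is an $\mathcal N(\bar\varphi_v,1/4)$ variable conditioned to be nonnegative. It is thus stochastically dominated by $\bar\varphi_v^++|\mathcal N(0,1/4)|$. At each neighbor of $v$, $\varphi-H$ is centered Gaussian with variance at most $1$. Therefore $m(v)\le C_p+E_v[m(S_{\zeta'})]$, where $\zeta'$ is the return time to $V_+\cup V_-\cup D^c$. Iterate this until the walk hits $V_-\cup D^c$. The expected number of iterations is bounded, since from $V_+$ the walk hits that set within two steps with probability at least $1/16$. Finally, $H(x)^+$ is at most the harmonic average of $\varphi^+$.
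\end{proof}

In the rest of this section $D^c$ is connected and $A\subset D^c$. \emph{Mark} every face with a corner in $D^c$. Then repeatedly mark every face which shares with a marked face an edge whose endpoints have different colors. Let $V$ be the set of corners in $D$ of marked faces, and let $\cS$ be generated by $V$ and the colors on $V$. Conditioning on $\cS$ simply prescribes these colors. Let $\widehat K$ be the union of $K$ and the components of $K^c$ contained in $D$.

\begin{lemma}\label{meas}
The set $\widehat K$ is $\cS$-measurable. A vertex of $\widehat K\cap D$ with a neighbor outside $\widehat K$ is closed and belongs to $K\cap V$.
\end{lemma}

\begin{proof}
Draw the dual edges which separate different colors. In a face with four of them, pair them so as to leave the open diagonal uncut if it is an edge of $\G$, and the closed diagonal otherwise. The curves through unmarked faces are loops surrounding no vertex of the unbounded connected set $V\cup D^c$. Erase them one at a time, innermost first, by flipping the colors inside. Each flip either deletes an open cluster disjoint from $A$ or fills a hole of an open cluster, so $\widehat K$ is unchanged. The final coloring is a function of $\cS$, and each of its two-colored faces is marked. In both colorings, a vertex as in the statement belongs to $K\setminus\cO$. It is therefore closed and is a corner of a two-colored face.
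\end{proof}

In particular, given a walk started in $D^c$, its hitting time of $K$ and its distances to $K$ before that time are $\cS$-measurable. So is $\cD$.

\begin{lemma}\label{apriori}
Suppose that $|g|\le N^{\alpha/2}$ on $\partial D$ and $|g|\le C$ on $\partial D\cap B(v,cN)$. Conditionally on $\cS$, on the event $\{v\in V\}$, the following hold for $R\le\sqrt N$.
\begin{itemize}
\item[a)] $\|\varphi_x\|_p\le C_p\sqrt{\log(2+|x-v|)}$ for $x\in B(v,30R)$. Consequently $\max_{B(v,30R)}|\varphi|\le R^{\alpha/2}$ with probability $1-o_R(1)$.
\item[b)] $\|\cE(\varphi,f)\|_2\le C$ for every bump $f$ supported in $D\cap B(v,30R)$.
\item[c)] $\|\eta(w,R)\|_2\le C$ if $|w-v|\le20R$ and $B(w,R)\subset D$.
\item[d)] $\Pm(|\varphi_v|\le t\mid\cS)\le Ct$ for $t>0$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $V_\pm$ be the open and closed parts of $V$. Lemma~\ref{onesided} applies with both signs. Following marked faces from $v$ to $D^c$, we find in each of $V_\pm\cup D^c$ an unbounded $\G_2$-path starting within distance $2$ of $v$. By Beurling's estimate, $\|H(x)\|_p\le C_p+CN^{\alpha/2}(R/N)^\alpha\le C_p'$ on $B(v,40R)$. The difference $\varphi-H$ is a zero boundary field in $D\setminus V$, and the same estimate gives
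\[
G_{D\setminus V}(x,y)\le C\log\Big(2+\frac{|x-v|}{1+|x-y|}\Big).
\]
This proves a), the second assertion by a union bound with $p$ large. For b), use $\sum|\Delta f|\le C$ and $\operatorname{Var}\cE(\varphi-H,f)\le\cE(f,f)\le C$. From a point of $B(w,0.95R)$, the walk exits $B(w,R)$ at any given vertex with probability at most $C/R$. So the harmonic extension at such a point is bounded in $L^2$, and the mean value inequality gives c). For d), the density of $\varphi_v$ given its color and all other values is at most $C(1+|\bar\varphi_v|)$.
\end{proof}

\section{The height of a cluster boundary}\label{s.gap}

Call a sequence of environments of sizes $N\to\infty$ \emph{admissible} if $z=\E[\Psi_\tau\mid\cD]$ stays bounded away from $0$. Define the probability measure $\Q[\,\cdot\,]=z^{-1}\E[\Psi_\tau\,\cdot\mid\cD]$. In this section, $o(1)$ refers to $N\to\infty$ along such a sequence, with all other scales fixed. Constants do not depend on the sequence.

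\subsection{The field seen from the hitting point}

Let $t_R$ be the first time at which the walk is in $B(2N/3)$ and within distance $R$ of $K$. Every point of $K$ is joined to $D^c$ by a $\G$-path in $K$. Hence, given the field and the walk up to $t_R\le\tau$,
\begin{equation}\label{diam}
\operatorname{diam}S[t_R,\tau]\le kR\quad\text{with probability at least }1-Ck^{-\alpha}-o(1).
\end{equation}
So the weight may be evaluated at any time in $[t_R,\tau]$ at a cost $o(1)$, and \eqref{diam} also holds under $\Q$.

For $w\in B(3N/5)$, let $\sigma(w,R)$ be the hitting time of $\partial B(w,R)$, and put
\[
\cX(w,R)=\cD\cap\{\sigma(w,R)<\tau\}\cap\{K\cap B(w,R)\ne\varnothing\}.
\]
Given the walk, this event is $\cS$-measurable and implies that $V$ meets $B(w,R)$, by Lemma~\ref{meas}. Its last condition depends only on the field off $B(w,R)$. Thus $\cX(w,R)$ is decreasing in the field on $B(w,R)$. For a family $F=(F_w)$ of events or random variables, let
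\[
\M_R[F]=\frac1{zR^2}\sum_w\E\big[\Psi_{\sigma(w,R)}F_w\,\big|\,\cD\big].
\]
Whenever the walk is within $3R$ of $K$ in $B(2N/3)$, it has probability at least $c$ of hitting $K$ before moving by $10R$. So given the field and the walk up to $t_{3R}$, the number of $w$ for which $\cX(w,R)$ holds has $L^2$ norm at most $CR^2$. On $\cD$, this event holds for all $w\in B(S_\tau,R)$. Therefore
\begin{equation}\label{mass}
\M_R[\cX]\le C+o(1),\qquad\Q\big(F_w\text{ for all }w\in B(S_\tau,R/20)\big)\le C\,\M_R[\cX\cap F]+o(1).
\end{equation}

\begin{lemma}\label{palmtame}
Fix the ratio $\ell/R\le1/100$, and let $F_w$ be the event that $B(w,R/10)$ is not $(M,\ell)$-tame. Then $\M_R[\cX\cap F]\le o_M(1)+o(1)$, uniformly in $R$. The same bound holds for the $\Q$-probability that $B(S_\tau,R/20)$ is not $(M,\ell)$-tame.
\end{lemma}

\begin{proof}
Fix $w$ and the walk, and write $\cX=\cX(w,R)$. By Lemma~\ref{apriori}, given $\cX$, condition (ii) fails with probability at most $C/M$. Likewise, each of $H_1=\{\eta(w,R)\le M_0\}$ and $H_2=\{\eta(w,R/2)\le M_0\}$ fails with probability at most $C/M_0$.

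Let $F'$ be the failure of (i). Let $\cX'\supset\cX$ be the event that $\cX$ holds once all of $B(w,R/2)$ is closed. It depends only on the field off that ball, so \eqref{comp} and \eqref{tame} give
\[
\Pm(F'\cap\cX\cap H_1\cap H_2)\le C(M_0)e^{-cM^2}\,\Pm(\cX'\cap H_1).
\]
Let $O$ be the event that a closed circuit in $B(w,0.8R)$ surrounds $B(w,0.6R)$. Then $\cX'\cap O\subset\cX$. Given the field off $B(w,R)$, both $\cX'$ and $O$ are decreasing. On $H_1$ the event $O$ has conditional probability at least $c(M_0)$, by \eqref{tame}, \eqref{CM} and \eqref{comp}. By the FKG inequality, $\Pm(\cX'\cap H_1)\le C(M_0)\Pm(\cX)$. Choosing first $M_0$ and then $M$ large, we get $\Pm(F_w\mid\cX)\le o_M(1)$. Now use \eqref{mass}.
\end{proof}

\begin{lemma}\label{opening}
With $\Q$-probability at least $1-o_k(1)-o(1)$, uniformly in $\ell$, the set $K$ still avoids $T\cup\big(S[0,\tau]\setminus B(S_\tau,k\ell)\big)$ after all of $B(S_\tau,\ell/2)$ is opened. Here $\tau$ refers to the original configuration.
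\end{lemma}

\begin{proof}
By Lemma~\ref{palmtame}, $B(S_\tau,3\ell)$ is $(M,\ell)$-tame except with probability $o_M(1)+o(1)$. Let $R=j\ell$ with $j$ large. Fix $w$ and the walk up to $\sigma(w,R)$. For $x\in\ell\Z^2\cap B(w,R/10)$, let $f_x$ be the function which raises the field along $B(x,2\ell)$. Call $x$ \emph{dangerous} if $B(x,2\ell)$ is tame and $\cX=\cX(w,R)$ holds for $\varphi$ but not for $\varphi+f_x$. We have $\sum_xf_x\le CMf$ for a bump $f$ supported in $B(w,R)$. By Lemmas~\ref{piv} and~\ref{apriori}b), the expected number of dangerous points is at most
\[
C(M)\sum_x\partial_{f_x}\cX\le C(M)\,\partial_f\cX\le C(M)\,\Pm(\cX),
\]
with constants independent of $j$. Given the field, the continuation of the walk hits $K$ in a given ball $B(x,\ell)$ with probability at most $Cj^{-\alpha}$, by Beurling's estimate. By \eqref{mass}, except with $\Q$-probability $C(M)j^{-\alpha}+o(1)$, there is therefore a $w\in B(S_\tau,R/20)$ for which the point $x\in\ell\Z^2$ nearest to $S_\tau$ is not dangerous.

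If $B(S_\tau,3\ell)$ is tame, adding $f_x$ opens a circuit around $B(S_\tau,\ell/2)$ which meets $\cO$. Outside this circuit, $K$ then grows at least as much as it does when the ball is opened. So opening the ball leaves $K$ disjoint from $T\cup S[0,\sigma(w,R)]$. By \eqref{diam}, the rest of the walk lies in $B(S_\tau,k\ell)$ except with probability $C(j/k)^\alpha+o(1)$. Choose $M$, $j$ and $k$ large, in this order.
\end{proof}

\subsection{Regeneration}

Fix $\delta=10^{-3}$ and a scale $L$. Tameness and linings now refer to $\ell=\delta L$. Let $\Pm^0$ be the law of the zero boundary field in $B(10L)$, and put
\[
\cA=B(4L)\setminus B(3L),\qquad\Gamma_+=[0,6L]\times\{0\},\qquad\Gamma_-=[-6L,-L/10]\times\{0\}.
\]
The \emph{pattern} $\mathcal P$ is the event that $\Gamma_+$ is open-lined, $\Gamma_-$ is closed-lined, and exactly one open cluster of the configuration restricted to $\cA$ crosses $\cA$. The following is proved in Appendix~\ref{s.pattern}.

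\begin{lemma}\label{pattern}
$\Pm^0(\mathcal P)\ge c$ for all large $L$.
\end{lemma}

Let $\omega$ be the restriction of the field to $B(4L)\setminus B(L)$. Let $K_0$ be the set $K$ obtained by opening $B(4L)^c$ and taking it as $A$. Let $y_0$ be a vertex nearest to $(-3L/2,0)$, and let $B_*=B(y_0,\delta L/4)$. Given a set $\Omega$ of values of $\omega$, let $\cR_w$ be the event that the following hold, in coordinates centered at $w$:
\begin{itemize}
\item the walk first visits $B_*$ at a time $\sigma'<\sigma(w,L)$, and $\omega\in\Omega$;
\item for every coloring of $B(L)$, the set $K$ avoids $T\cup S[0,\sigma']$ and agrees with $K_0$ on $B(2L)$.
\end{itemize}
This event is determined by the field off $B(w,L)$ and the walk up to $\sigma(w,L)$.

\begin{lemma}\label{regen}
If $\Pm^0(\mathcal P,\omega\in\Omega)\ge p>0$, then $\M_{30L}[\cR]\ge c(p)-o(1)$.
\end{lemma}

\begin{proof}
Write $\pi=S[0,\sigma(w,30L)]$. Let $\mathcal B_w$ be the event that
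\begin{itemize}
\item[1)] $98L\le d(w,K)\le101L$, and $\pi\cap B(w,2kL)$ is at distance at least $100L$ from $K$;
\item[2)] $K$ avoids $T\cup(\pi\setminus B(w,kL))$, even after $B(w,200L)$ is opened;
\item[3)] $\eta(w,10L)\le M_0$.
\end{itemize}
Consider, under $\Q$, the points $w$ within distance $L$ of $S(t_{100L})$. They satisfy 1) with probability $1-o(1)$. For a large constant $k\ge200$ they all satisfy 2) with probability at least $0.9$, by \eqref{diam} and Lemma~\ref{opening} applied at a large multiple of $L$. For a large constant $M_0$, at least half of them satisfy 3) with probability at least $0.9$, by Lemma~\ref{apriori}c). Hence $\M_{30L}[\mathcal B]\ge c-o(1)$.

Given $\pi$, the event $\mathcal B_w$ depends only on the field off $B(w,10L)$. By \eqref{comp} we may therefore also require $\mathcal P\cap\{\omega\in\Omega\}$ around $w$, and keep mass $cp^2-o(1)$. Moreover $\mathcal B_w\subset\cX(w,20kL)$. By Lemma~\ref{palmtame} with $R=20kL$ and $M=M(p)$ large, we may further require that $B(w,2kL)$ be $(M,\delta L)$-tame. Call the resulting event $\mathcal B'_w$; then $\M_{30L}[\mathcal B']\ge c(p)-o(1)$.

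Work on $\mathcal B_w'$ in coordinates centered at $w$, and let $v$ be a nearest point of $K$. By 1), the directions of $v$ and of the endpoint of $\pi$ differ by more than $60^\circ$. Choose a curve $\Gamma'_+$ from $(6L,0)$ to $v$ and a curve $\Gamma_-'$ from $(-6L,0)$ to the endpoint of $\pi$. Take them radial except between the radii $10L$ and $20L$, of length at most $CL$, and at distance at least $L$ from each other. The part of $\Gamma'_+$ outside $B(20L)$ is within $81L$ of $v$. So by 1), $\Gamma'_+$ is also at distance at least $L$ from $\pi$.

Raise the field along $\Gamma'_+$, and lower it along $\Gamma'_-\cup(\pi\cap B(kL))$. This preserves $\omega$ and $\mathcal P$, and it closes no vertex of $\cO$. For the new field, and for any coloring of $B(L)$, we observe the following.
\begin{itemize}
\item By 2) and the closed linings, $K$ avoids $T\cup\pi$. It also avoids the $\delta L/2$-neighborhood of the part of $\Gamma'_-\cup\Gamma_-$ leading to $y_0$.
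\item The open circuits along $\Gamma'_+\cup(\Gamma_+\setminus B(2L))$ meet the old $\cO$ and cross $\cA$. So the unique crossing cluster of $\cA$ is joined to $A$. Any open path from the vicinity of $B(2L)$ to $B(4L)^c$ meets this cluster, and hence $K=K_0$ on $B(2L)$.
\end{itemize}
The walk follows that neighborhood from the end of $\pi$ to $B_*$ with probability at least $c$, and then $\cR_w$ holds for the new field.

The function $f$ that we added ranges over a set of at most $C$ elements. By tameness, $|\cE(\varphi,f)|+\cE(f,f)\le CM^2$. The equality in \eqref{CM} thus gives $\Pm(\cR_w\mid\pi)\ge c(p)\Pm(\mathcal B_w'\mid\pi)$. Both events are contained in $\cD$ and the weight is a function of $\pi$, so summing over $w$ finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{gap}]
Let $\tau_0$ be the hitting time of $K_0$. For a walk started at $y$, put
\[
Z_\omega(y)=\E^0\big[\psi(S_{\tau_0}/L);\ S[0,\tau_0]\subset B(2L)\,\big|\,\omega\big],
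\]
and define $Y_\omega(y)$ in the same way with an extra factor $\varphi(S_{\tau_0})$. On $\mathcal P$, the walk from $y_0$ can follow $\Gamma_-$ and then loop around the origin in $B(L/4)$. Hence $Z_\omega(y_0)\ge c\,\Pm^0(\mathcal P\mid\omega)$. By Lemma~\ref{pattern}, with $\Pm^0$-probability at least $c$,
\begin{equation}\label{goodomega}
\mathcal P\text{ holds},\qquad Z_\omega(y_0)\ge c,\qquad|\omega|\le L^{\alpha/2}.
\end{equation}
Such an $\omega$ defines an environment of size $L$ with $T=\varnothing$. In particular, admissible sequences exist.

Let $a^-$ and $a^+$ be the infimum and supremum of all limit points of $\Q[\varphi(S_\tau)]$ along admissible sequences. By Lemmas~\ref{meas} and~\ref{apriori}, $-C\le a^-\le a^+\le-c$. By the same lemmas $\E[|\varphi(S_\tau)|\Psi_\tau\mid\cD]\le Cz$, which takes care of sequences with $z\to0$. So there is $\eps(N)\to0$ such that in every environment of size $N$,
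\begin{equation}\label{extremal}
\E[(\varphi(S_\tau)-a^+)\Psi_\tau\mid\cD]\le\eps(N),\qquad\E[(a^--\varphi(S_\tau))\Psi_\tau\mid\cD]\le\eps(N).
\end{equation}
It suffices to show that $a^-=a^+$. Suppose not, and let constants depend on $a^+-a^-$.

Under \eqref{goodomega}, a closed circuit keeps $K_0$ away from $B(y_0,\delta L/2)$. So the functions $a^+Z_\omega-Y_\omega$ and $Y_\omega-a^-Z_\omega$ are harmonic on this ball. They are at least $-\eps(L)$ there by \eqref{extremal}, and their sum at $y_0$ is at least $c$. By Harnack's inequality, one of them is at least $c_1>0$ on all of $B_*$. The two cases are treated identically, so assume that for infinitely many $L$ the set
\[
\Omega=\big\{\omega:\ |\omega|\le L^{\alpha/2},\ a^+Z_\omega-Y_\omega\ge c_1\text{ on }B_*\big\}
\]
satisfies $\Pm^0(\mathcal P,\omega\in\Omega)\ge c$.

Take such an $L$ and any admissible sequence. With $\kappa=\sum_x\psi(x/L)\asymp L^2$, \eqref{diam} and Lemma~\ref{apriori}a) give
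\[
\Q[\varphi(S_\tau)]-a^+=\frac1{z\kappa}\sum_w\E\Big[\Psi_{\sigma(w,30L)}\,\psi\Big(\frac{S_\tau-w}L\Big)\big(\varphi(S_\tau)-a^+\big)\,\Big|\,\cD\Big]+o(1).
\]
In the term indexed by $w$, condition on the field off $B(w,L)$ and on the walk up to $\sigma(w,L)$. We split the term into three parts.

The first is where $|\varphi|>L^{\alpha/2}$ somewhere on $\partial B(w,L)$. By Lemma~\ref{apriori}a), these parts contribute $o_L(1)$ in total.

The second is where $\cR_w$ holds and $S[\sigma',\tau]\subset B(w,2L)$. By the Markov property of the field, and of the walk at $\sigma'$, it equals
\[
-\E\big[\Psi_{\sigma(w,30L)}\,(a^+Z_\omega-Y_\omega)(S_{\sigma'}-w);\ \cR_w\,\big|\,\cD\big].
\]
By Lemma~\ref{regen}, these parts contribute at most $-c+o(1)$.

The third part is the remainder. Under the conditioning it is described by an environment of size $L$, in which $T$ is replaced by $T\cup S[0,\sigma(w,L)]$. Its weight is $\psi$, possibly multiplied by the indicator that the walk has left $B(w,2L)$. This part vanishes unless $K$ meets $B(w,L)$. By \eqref{extremal} it is therefore at most $\eps(L)\,\E[\Psi_{\sigma(w,30L)};\cX(w,L)\mid\cD]$. Since $\cX(w,L)\subset\cX(w,30L)$, these parts contribute at most $C\eps(L)+o(1)$ by \eqref{mass}.

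Altogether $\limsup\Q[\varphi(S_\tau)]\le a^+-c+o_L(1)$ for every admissible sequence. For large $L$ this contradicts the definition of $a^+$. The theorem follows with $\lambda=-a^+$.
\end{proof}

\section{Exact crossing probabilities}\label{s.formula}

We now prove Theorem~\ref{formula}. Work on $\{K\cap I=\varnothing\}$. For $x\in K$, let $\mu_K(x)\le4$ be the mass of paths from $I$ to $x$ which step into $D$ and whose intermediate vertices lie in $D\setminus K$. Let $Q$ be the mass of excursions in $D$ from $I$ to $I$ which meet $K$. Put
\[
X=\sum_{x\in K}\mu_K(x)(\varphi_x+\lambda),\qquad m_n=(a+\lambda)\mathfrak c_n,\qquad m=(a+\lambda)\mathfrak c .
\]
For $x\in D$, let $j(x)$ be the number of its neighbors in $I$, and let $W=\sum_xj(x)(\varphi_x+\lambda)$. Under $\Pm_0$, the variable $W$ has mean $m_n$ and variance $\langle j,G_Dj\rangle$, and $d\Pm_\theta/d\Pm_0$ is proportional to $e^{\theta W}$. Given $(K,\varphi|_K)$, it is Gaussian with mean $X$ and variance $\langle j,G_{D\setminus K}j\rangle=\langle j,G_Dj\rangle-Q$. So for the law of $(K,\varphi|_K)$, on $\{K\cap I=\varnothing\}$,
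\begin{equation}\label{RN}
\frac{d\Pm_\theta}{d\Pm_0}=\exp\big(\theta(X-m_n)-\theta^2Q/2\big).
\end{equation}
On $\{d(K,I)>\eps n\}$, both $Q$ and $\mu_K(K)$ are at most $C(\eps)$. By \eqref{RN}, all exponential moments of $X$ on this event are then bounded uniformly in $n$.

Let $T\supset I$ and $\cD=\{K\cap T=\varnothing\}$. Suppose that $B(w,3L)\subset D\setminus T$, and let $\mathcal G_w$ be the event that $|\varphi|\le L^{\alpha/2}$ on $\partial B(w,L)$. Then
\begin{equation}\label{local}
\Big|\E_\theta\Big[\sum_x\mu_K(x)(\varphi_x+\lambda)\,\psi\Big(\frac{x-w}L\Big);\ \cD\cap\mathcal G_w\Big]\Big|\le o_L(1)\,\E_\theta\big[\mu_K(B(w,2L));\ \cD\big].
\end{equation}
To see this, fix the field off $B(w,L)$ and the path from $I$ up to its first visit to $\partial B(w,L)$. Add this path to $T$, and apply Theorem~\ref{gap} to its continuation, with the weight set to zero once it leaves $D$. Only configurations in which $K$ meets $B(w,L)$ contribute. In those, the continuation hits $K$ inside $B(w,2L)$ with probability at least $c$, which gives the right-hand side.

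\begin{proof}[Proof of \eqref{eq.formula}]
Pass to a subsequence along which $(K/n,X,Q)$ converges in law under $\Pm_0$, using the Hausdorff distance and allowing infinite values. Denote the limit by $(\cK,X,Q)$, and let $\mathsf d$ be the distance from $\cK$ to the limit of $I/n$. On $\{\mathsf d>0\}$, $X$ and $Q$ are finite. By the invariance principle and Beurling's estimate, $Q$ is there the corresponding Brownian excursion mass, and so it is a function of $\cK$.

Let $T$ be the union of the $\eps n$-neighborhood of $I$ and finitely many balls $B(nx_k,ns_k)$. We require that $\eps$ and $s_k$ are not atoms of the laws of $\mathsf d$ and $d(x_k,\cK)$. We claim that
\begin{equation}\label{meanzero}
\E_\theta[X;\cD]\longrightarrow0.
\end{equation}
Take $L=\sqrt n$, so that $\Pm_\theta(\mathcal G_w^c)$ decays faster than any power of $n$. Sum \eqref{local} over $w$ and divide by $\sum_x\psi(x/L)$. What remains is the contribution of vertices within $4L$ of $T\cup A\cup J$. By Lemma~\ref{onesided} for the negative part, given $\cO$, the values $\varphi_x$ with $\mu_K(x)>0$ are bounded in $L^2$. It thus suffices to show that the $\mu_K$-mass of these vertices tends to $0$ in probability on $\cD$.

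The event $\{0<d(K,T)\le4L\}$ has vanishing probability, by \eqref{RN} and the choice of the radii. Next, stop a path from $I$ when it first comes within $4L$ of $A\cup J$ at a point $y\notin T$. The stopped paths do not depend on the field and have bounded total mass. Those for which $y$ is within $\beta n$ of a corner of the square have mass tending to $0$ with $\beta$. For the others we use \eqref{cut}, after changing the distant boundary values by \eqref{comp}. If $y$ is near $A$, then with probability tending to one an open excursion attached to $A$ separates $y$ from $I$, so the path has met $K$ earlier. If $y$ is near $J$, then with probability tending to one a closed excursion separates $B(y,n^{3/4})$ from $A$, and the path leaves $D$ within $B(y,n^{2/3})$. This proves \eqref{meanzero}.

By \eqref{RN} and uniform integrability, the limit satisfies
\[
\E\big[Xe^{\theta X-\theta^2Q/2};\ \mathsf d>\eps,\ d(x_k,\cK)>s_k\text{ for all }k\big]=0.
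\]
These events form a $\pi$-system generating $\sigma(\cK)$ on $\{\mathsf d>0\}$. Hence $\E[Xe^{\theta X}\mid\cK]=0$ there. Subtracting the cases $\theta=1$ and $\theta=0$ gives $\E[X(e^X-1)\mid\cK]=0$, so $X=0$ on $\{\mathsf d>0\}$. Along the subsequence, the left-hand side of \eqref{eq.formula} is therefore
\[
F(\theta)=e^{-\theta m}\,\E\big[e^{-\theta^2Q/2};\ \mathsf d>0\big].
\]

We have $F(\theta)=1$ when $\theta$ is sufficiently negative. Indeed, by \eqref{comp} we may replace the values on $A$ by $0$ when looking for closed excursions near $I$. Cover the part of $I$ at distance more than $\beta n$ from its endpoints, if it has any, by $C/\eps$ balls of radius $2\eps n$. By \eqref{cut}, closed excursions cut all of them off from $A$, except with probability $C\eps^{-1}(C\eps/\beta)^{c\theta^2}$. This tends to $0$ with $\eps$ if $c\theta^2>1$. Since $\lambda>0$, the balls of radius $2\beta n$ around the endpoints are cut off with probability tending to one as $\beta\to0$.

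Now $F$ is analytic on $(-\infty,0)$ and continuous at $0$, so $F=1$ on $(-\infty,0]$. For $\theta>0$ it follows that $F(\theta)=e^{-2\theta m}F(-\theta)=e^{-2\theta m}$. This value does not depend on the subsequence. Since the probabilities are monotone in $\eps$, a diagonal argument gives \eqref{eq.formula} with both $\liminf$ and $\limsup$.
\end{proof}

\begin{proof}[Proof of the last assertion of Theorem~\ref{formula}]
Only $\theta>0$ needs an argument. Take $T=I$ and let $\theta$ range over $[\theta_0,\theta_1]\subset(0,\infty)$. Let $u$ be the harmonic measure of $I$, set to $0$ off $D$. By \eqref{RN},
\begin{equation}\label{deriv}
\partial_u\cD=-\frac d{d\theta}\Pm_\theta(\cD)=\E_\theta[\theta Q+m_n-X;\ \cD].
\end{equation}
In the annulus $\mu_K(K)=Q+\mathfrak c_n$. We now sum \eqref{local} with $L$ large but fixed.

To control the field near a vertex $x$, we apply Lemmas~\ref{meas} and~\ref{apriori} in $D\cap B(x,\sqrt n)$, given the field elsewhere. Their hypotheses hold outside an event of superpolynomially small probability, and $\cD$ and $\mu_K(x)$ are $\cS$-measurable. So the events $\mathcal G_w^c$ contribute at most $o_L(1)\E_\theta[\mu_K(K);\cD]+C$.

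The vertices within $4L$ of $A$ carry bounded $\mu_K$-mass, and $\varphi\le a$ on the support of $\mu_K$. Let $x$ be within $4L$ of $I$. Given $\cD\cap\{\mu_K(x)>0\}$, and up to the same negligible event, we have $|\varphi|<M$ on $B(x,6L)$ with probability at least $1/2$, for some $M=M(L)$. In that case adding $f_x=M\mathbf 1_{D\cap B(x,5L)}$ destroys $\cD$. As $\sum_xf_x\le C(L)u$, Lemma~\ref{piv} bounds the expected number of such $x$ on $\cD$ by $C(L)\partial_u\cD+C$. Altogether,
\[
\E_\theta[X;\cD]\le o_L(1)\,\E_\theta[Q;\cD]+C(L)(1+\partial_u\cD).
\]
Fix $L$ so that the factor $o_L(1)$ is at most $\theta_0/2$. Then \eqref{deriv} gives $\E_\theta[Q;\cD]\le C(1-\frac d{d\theta}\Pm_\theta(\cD))$. Integrating, we find $\theta(n)\in[\theta_0,\theta_1]$ with $\E_{\theta(n)}[Q;\cD]\le C$.

If $d(K,I)\le\eps n$, then $K$ meets all the excursions going around some boundary point at scales between $2\eps n$ and $cn$, so $Q\ge c\log(1/\eps)$. By Markov's inequality and monotonicity in $\theta$,
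\[
\Pm_{\theta_1}\big(d(K,I)>\eps n\big)\le\Pm_{\theta_1}(\cD)\le\Pm_{\theta_0}\big(d(K,I)>\eps n\big)+\frac C{\log(1/\eps)}.
\]
Let $n\to\infty$, then $\eps\to0$, and finally $\theta_0\uparrow\theta_1$.
\end{proof}

\section{Critical values for the Gaussian free field}\label{s.crit}

We prove Theorem~\ref{main}, with the constants $\lambda_i$ of Theorem~\ref{gap}.

\begin{proof}[Proof of \eqref{super} and \eqref{sub}]
Take the annulus with $\rho=r/4$, $a=1$ and $\theta=\lambda_i-h$. On this annulus, the field of the disk minus $h$ is the sum of a field of law $\Pm_\theta$ and an independent harmonic function. The latter vanishes on $I$, and its supremum over $\{|x|\ge rn/3\}$ is tight. By \eqref{comp}, the two laws restricted to $\{|x|\ge rn/2\}$ are mutually contiguous. So it suffices to prove both statements for open paths under $\Pm_\theta$.

If $h<\lambda_i$, then $\Pm_\theta(K\cap I\ne\varnothing)$ has a positive limit by Theorem~\ref{formula}. This gives \eqref{super}.

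Let $h\ge\lambda_i$. By the isomorphism and \eqref{comp}, with probability at least $c$ an open excursion from $A$ contains a circuit in $B((1+r)n/2)$ around $B(rn)$. By the FKG inequality, the probability of an open path from $B(rn)$ to $\{|x|\ge(1-\eps)n\}$ is then at most $C\,\Pm_\theta(d(K,I)\le2\eps n)$. Now \eqref{sub} follows from \eqref{eq.formula}, since $\theta\le0$.
\end{proof}

\begin{proof}[Proof that $\lambda_i+\lambda_{2-i}=\sqrt{\pi/2}$]
Put $s=\lambda_i+\lambda_{2-i}$ and $q=2^{-2s^2/\pi}$. Consider the square with values $\lambda_{2-i}$ on the left and right sides, and $-\lambda_i$ on the top and bottom. There is either an open left-right $\G_i$-crossing or a closed top-bottom $\G_{2-i}$-crossing. Apply Theorem~\ref{formula} to $\varphi$ and to $-\varphi$, with $a+\lambda=\theta=s$. By \eqref{log2}, each crossing has probability at most $1-q+o(1)$. Hence $q\le1/2$.

Conversely, let $I'$ and $J'$ be segments of the right and top sides, at macroscopic distance from the corners. Let $F_1$ be the event that an open $\G_i$-path from the left side comes within $\eps n$ of $I'$. Let $F_2$ be the event that a closed $\G_{2-i}$-path from the bottom comes within $\eps n$ of $J'$. Lowering the rest of the right side to $-\lambda_i$ only decreases $\Pm(F_1)$. So by Theorem~\ref{formula}, $\liminf_n\Pm(F_1)\ge1-q'$ for all $\eps$, where $q'\to q$ as the segments increase to the full sides. The same holds for $F_2$.

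On $F_1\cap F_2$, extend the two paths by straight segments to crossings of the square. These crossings share a vertex. So either the open path comes within $2\eps n$ of $J'$, or the closed path comes within $2\eps n$ of $I'$. Both events have vanishing probability as $n\to\infty$ and $\eps\to0$, by Theorem~\ref{formula} with $\theta=0$ and $A$ a pair of opposite sides. Hence $2(1-q')\le1$. We conclude that $q=1/2$, that is, $s^2=\pi/2$.
\end{proof}

\begin{proof}[Proof that $\lambda_0<\lambda_2$]
By \eqref{super} and \eqref{sub}, $\lambda_0\le\lambda_2$. Suppose that both equal $\lambda=\sqrt{\pi/8}$, and consider the square with boundary values $\pm\lambda$ as above. Switch on each face with probability $t$, independently; a face that is on receives both diagonals. Let $P(t,s)$ be the probability that $\varphi+s$ has an open crossing from the first column to the last. We claim that
\begin{equation}\label{AG}
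\partial_sP\le C\,\partial_tP\qquad\text{for }t\in[1/4,3/4],\ |s|\le\lambda/2.
\end{equation}

Given the faces and the other values, the density of $\varphi_x+s$ at $0$ is at most $C(1+|\bar\varphi_x|)$ times the probability that $x$ is closed. Therefore
\[
\partial_sP\le C\sum_x\E\big[1+|\bar\varphi_x|;\ x\text{ is closed and pivotal}\big].
\]
The proof of Lemma~\ref{meas} applies to any fixed set of diagonals, and erasing loops does not affect which vertices are closed and pivotal. So this event is $\cS$-measurable given the faces, and it implies $x\in V$. By Lemma~\ref{apriori}a), each summand is at most $C$ times the probability that $x$ is pivotal and $|\varphi|\le C$ on $B(x,30)$. When $|\varphi|\le C$ on $\partial B(x,20)$, every choice of colors and faces in $B(x,20)\cap D$ has conditional probability at least $c$. By Russo's formula, it remains to find a choice which makes some face in this ball pivotal.

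Open $x$. Then close vertices and switch off faces of the ball for as long as a crossing remains. If some face is still on, it is pivotal. Otherwise every open vertex of the ball is pivotal, and so lies on a shortest crossing $\gamma$. Take five consecutive vertices $v_{-2},\dots,v_2$ of $\gamma$ in $B(x,10)$.

If $\gamma$ turns at one of $v_{-1},v_0,v_1$, close that vertex; the face inside the turn becomes pivotal. If not, let $e$ be a unit normal to this segment pointing toward the middle of the square. The vertices $v_{\pm1}+e$ are closed, since $\gamma$ is shortest. Close $v_0$ and open $v_0+e$. The latter has at most one open neighbor and is not in the first or last column, so there is no crossing. Switching on the two faces containing $v_0$ and $v_0+e$ restores one. If they are switched on one after the other, one of them is pivotal at its turn. This proves \eqref{AG}.

By \eqref{AG} and monotonicity, there is $s_0\in(0,\lambda/2)$, independent of $n$, with $P(1,-s_0)\ge P(0,0)$. By duality, symmetry and Theorem~\ref{formula}, $P(0,0)=1-P(1,0)\ge1/2-o(1)$. On the other hand, raise the top and bottom values of $\varphi-s_0$ back to $-\lambda$. Theorem~\ref{formula} then gives
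\[
\limsup_{n\to\infty}P(1,-s_0)\le1-2^{-2(2\lambda-s_0)^2/\pi}<1/2 .
\]
This contradiction completes the proof of Theorem~\ref{main}.
\end{proof}

\section{The vacant set up to the boundary}\label{s.vacant}

\begin{proof}[Proof of Theorem~\ref{vacant}]
Fix $u<u'<\pi/3$, and consider first the Brownian excursion cloud in the upper half-plane. By \cite[Theorem 3.8]{DEPTV} and conformal invariance, at intensity $u'$ the vacant component of $\mathrm i$ accumulates on the boundary with positive probability. It is almost surely bounded, since some excursion separates $\mathrm i$ from infinity. Put $R(x,s)=[x-bs,x+bs]\times[0,bs]$. Choose $b\ge4$ so that with positive probability this component lies in $R(0,1/2)$ and accumulates on $\R$.

Let $\eps=10^{-j}$. Say that $x\in\eps\Z$ is \emph{reached} if a path in $R(0,1/2)\cap\{\operatorname{Im}\ge\eps\}$, vacant at intensity $u$, joins $\mathrm i$ to $[x,x+\eps]+\mathrm i\eps$. Let $N_\eps$ be the number of reached points. The additional excursions of intensity $u'-u$ and diameter in $(\eps,10\eps]$ separate all reached segments from $\mathrm i$ with conditional probability at least $c^{N_\eps}$, independently in $j$. Hence $N_\eps\to\infty$ with positive probability, and $\E N_\eps\to\infty$.

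By the FKG inequality, given that $x$ is reached, with probability at least $c$ no excursion of diameter at least $\eps/2$ meets $R(x,2\eps)$. We can therefore fix a small $\eps$ and a finite set $\Lambda\subset\eps\Z$, whose points are at least $10b\eps$ apart, such that the expected number of $x\in\Lambda$ with both properties is at least $3$.

In the lattice disk of radius $n$, define $R(x,s)$ using arc length and distance to the circle as coordinates. Its \emph{root} is a vertex nearest to $(x,s)$. For $y\in\Lambda$, call $R(x+sy,\eps s)$ a \emph{child} of $R(x,s)$ if the excursions with diameter in $[\eps s/2,s/2)$ avoid it, and also avoid some lattice path in $R(x,s)$ which joins the two roots at depth at least $2\eps s/3$. As $s\to\infty$ and $s/n\to0$, these excursions, rescaled by $s$, converge locally to those of the Brownian cloud. This is Donsker's theorem; compare \cite[Lemma 4.6]{ALS}. Avoiding a fixed compact set is an open condition. So there are $s_0$ and $\beta>0$ such that the expected number of children is at least $2$ whenever $s_0\le s\le\beta n$.

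Start from a box with $s=\beta n$. The offspring of different boxes are independent. Indeed, different generations use different diameters, and boxes of the same generation are too far apart to be met by the same relevant excursion. The number of children is bounded, so by the second moment method the tree reaches a scale $s<s_0$ with probability at least $c$. With conditional probability at least $c$, no excursion of diameter less than $s/2$ meets a chosen last box. Independently, with probability at least $c$, there is no excursion of diameter at least $\beta n/2$. On these events the last box and the paths along its ancestral line are vacant, and so is a path from $0$ to the first root.
\end{proof}

\appendix
\section{Appendix: A unique crossing cluster}\label{s.pattern}

\begin{proof}[Proof of Lemma~\ref{pattern}]
Let $\Gamma^*$ be the $10\delta L$-neighborhood of $\Gamma_-$. Let $F_1$ be the event that $\cA$ has an open crossing, but that no crossing cluster of $\cA$ meets $\Gamma^*$. Let $F_2$ be the event that $\Gamma_+$ is open-lined. Raising along $\Gamma_+$ and lowering along $\Gamma^*$, we get $\Pm^0(F_1\cap F_2)\ge c$ from \eqref{tame} and \eqref{CM}.

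On $F_1$, let $\gamma_1$ and $\gamma_2$ be the open crossings of the slit annulus $\cA\setminus\Gamma_-$ closest to the two sides of the slit. Let $U$ be the set of vertices strictly between them. The two crossings and $F_1$ are determined by exploring $U^c$. So given the $\sigma$-field $\mathcal F$ generated by the crossings and $\varphi|_{U^c}$, the field in $U$ is a dGFF. Let $H$ be its mean. Let $F_3$ be the event that $\gamma_1$ and $\gamma_2$ are joined by an open path in $U\cup\gamma_1\cup\gamma_2$. On $F_1\cap F_3$ the crossing cluster is unique.

We claim that for each $\beta>0$,
\begin{equation}\label{join}
\Pm^0(F_3\mid\mathcal F)\ge c(\beta)\quad\text{on $F_1$, outside an event of probability }\beta .
\end{equation}
We may assume that $\gamma_1$ and $\gamma_2$ neither meet nor are adjacent. Write $\cA_s=\{x:||x|-3.5L|\le sL\}$.

\emph{Step 1: excursions between the crossings.} Let $\nu$ be the restriction of $\mu$ to the excursions in $U$ from $\gamma_1$ to $\gamma_2$ which stay in $\cA_{0.1}$. A walk from $(-3.5L,0)$, killed outside $B(10L)$, goes once around $\cA_{0.1}$ in a given direction with probability at least $c$. It then contains such an excursion. Its Green function is bounded off $\Gamma^*$, so $\nu$ has mass at least $c$.

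Apply Section~\ref{s.apriori} to the slit annulus, given the field outside it. The latter is bounded by $L^{\alpha/2}$ with probability $1-o_L(1)$. Erasing loops as in Lemma~\ref{meas} does not change $\gamma_1$ and $\gamma_2$, so they are $\cS$-measurable and contained in $V$. By Lemma~\ref{apriori}d) and Markov's inequality, except with probability $Ct+o_L(1)$, at least half of the mass of $\nu$ is on excursions with $\varphi\ge t$ at both ends.

\emph{Step 2: a lower bound on $H$.} Let $d_x=d(x,U^c)$. On $\{d_x>d\}$, $H(x)$ is the conditional expectation of the average of $\varphi$ under the exit distribution from $B(x,d)$. This average has variance at most $C\log(CL/d)$. Summing over dyadic $d$ shows that
\[
\Xi=L^{-3}\sum_{x\in U}d_xH(x)^2\quad\text{satisfies}\quad\E^0[\Xi;F_1]\le C.
\]
By the mean value inequality, $H(x)^2\le C\,\Xi\,(L/d_x)^3$.

Let $\rho_x=d(x,\cA^c)$, and let $x$ maximize $\rho_x^2H(x)^-$ over $U$. Since $H\ge0$ on $\gamma_1\cup\gamma_2$, Beurling's estimate in $B(x,\rho_x/2)$ gives $H(x)^-\le C(d_x/\rho_x)^\alpha H(x)^-$. Hence either $H(x)^-=0$ or $d_x\ge c\rho_x$. In both cases $(\rho_x/L)^2H(x)^-\le C\sqrt\Xi$. It follows that $H\ge-M$ on $U\cap\cA_{0.4}$, except with probability $C/M^2$.

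\emph{Step 3: joining the crossings.} Assume that the conclusions of both steps hold, with $t\le1$. Let $H_1$ be harmonic in $U$, equal to $\min(\varphi,1)$ on $\gamma_1\cup\gamma_2$ and to $0$ elsewhere off $U$. For $x\in U$, let $u(x)$ be the probability that the walk from $x$ leaves $\cA_{0.3}$ before hitting $\gamma_1\cup\gamma_2$, and set $u=0$ off $U$. By the maximum principle, $H+(M+1)u\ge H_1$ on $U\cap\cA_{0.3}$.

Let $\chi$ be a radial cutoff equal to $1$ on $\cA_{0.1}$ and supported in $\cA_{0.2}$. By \eqref{cacc}, $f=(M+1)\chi u$ has energy at most $C(M)$. On $U\cap\cA_{0.1}$, the field $\varphi+f$ dominates the dGFF in $U$ with mean $H_1$. By the isomorphism and Step 1, the latter is positive along some excursion in the support of $\nu$ with probability at least $1-e^{-ct^2}$. Now \eqref{join} follows from \eqref{CM}, with $t$ small and $M$ large depending on $\beta$.

Given $\mathcal F$, both $F_2$ and $F_3$ are increasing. The FKG inequality and \eqref{join} with $\beta$ small give $\Pm^0(F_1\cap F_2\cap F_3)\ge c$. By \eqref{tame}, we may also require that $\Gamma_-$ be $(M',\delta L)$-tame, for a large constant $M'$. Lowering the field along $\Gamma_-$ changes it only in $\Gamma^*$. This affects neither the crossing cluster nor $F_2$, and so it produces $\mathcal P$. A last application of \eqref{CM} finishes the proof.
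\end{proof}

\end{document}
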